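# The Beurling estimate for random walks in ergodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planar Brownian motion crosses the annulus $r<|z|<n$ without touching a given crossing curve with probability at most $C\sqrt{r/n}$. Kesten, and then Lawler and Limic, proved the same for translation invariant walks. We determine what remains of this estimate in a disordered medium. For every stationary ergodic field of conductances on $\mathbb Z^2$ with finite mean and nondegenerate effective conductivity, it holds up to a factor $\exp\{o((\log n)^{1/3})\}$. No mixing or ellipticity is assumed. This factor is optimal, even for uniformly elliptic media. On supercritical percolation clusters the estimate holds with no correction.

## 1 Introduction

Suppose a curve $K$ joins the circles of radii $r$ and $n$ about the origin. By Beurling's projection theorem, a Brownian motion started inside the smaller circle reaches the larger one before hitting $K$ with probability at most $C\sqrt{r/n}$. A radial segment shows that the exponent is sharp. Kesten [16] proved the estimate for simple random walk, in order to bound the growth of diffusion limited aggregation. Lawler and Limic [18] proved it for lattice walks with mean zero and $3+\delta$ moments.

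Those proofs rely on translation invariance and on precise asymptotics for the potential kernel. A walk among random conductances has neither. Crossing estimates give the bound with a small unspecified exponent (compare [8]). An invariance principle [4, 5] can be used to raise the exponent to $\frac12-o(1)$. Since the ergodic theorem has no rate, one might expect that nothing more is true in general.

We show that there is a universal rate, and we find it. The precise statements are in the next section. Informally, if $N=\log n$, a stationary ergodic medium can help the walk by a factor of at most $\exp\{o(N^{1/3})\}$, and every such rate is reached by some medium. For i.i.d. media such as percolation the factor is bounded. We know of no earlier Beurling estimate with exponent $1/2$ for any of these models.

The power $1/3$ has a simple explanation. The changes in the averaged medium from one scale to the next are always square summable, so in the worst case each has size about $N^{-1/2}$. They favor different directions for $K$. By turning through a fixed angle over $M$ scales, the curve loses $1/M$ in the logarithm of the escape probability and can gain $\sqrt{M/N}$. These balance at $M=N^{1/3}$, and the total over $N/M$ turns is $N^{1/3}$.

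Our argument differs from that of [16, 18]. A function vanishing on $K$ lifts to an odd function on the double cover of the punctured plane, as in [14]. Such functions satisfy the Hardy inequality of Laptev and Weidl [17] with constant $1/4$, and Agmon's method [1] converts this into the exponent $1/2$. This removes $K$ from the problem. The main task is to prove the Hardy inequality in the medium, with an error that is second order in the right sense.

For this we use the Tutte embedding and its dual, combined as in the theory of t-embeddings [3, 7, 15]. We also use Dorronsoro's theorem [11] and a square function bound in the spirit of [13]. Sections 3 and 4 contain these estimates, Section 5 derives the upper bounds, and Section 6 gives the example.

Planarity and reversibility are essential here, so our results do not contain the theorem of [18]. They also do not improve Kesten's bound for aggregation.

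## 2 Preliminaries

Let $\omega(b)\in[0,\infty)$ be conductances on the edges $b$ of $\mathbb Z^2$. Assume that they are stationary and ergodic under translations, with $\mathbf E\,\omega(b)<\infty$. An edge is *open* if $\omega(b)>0$. The effective conductivity is the matrix $\bar a$ defined by
$$\xi\cdot\bar a\,\xi=\inf_\varphi\ \mathbf E\sum_{j=1}^2\omega(0,\mathbf e_j)\,(\xi_j+\varphi\circ T_{\mathbf e_j}-\varphi)^2,$$
where $T_x$ is the shift and $\varphi$ ranges over bounded functions of the medium. We assume that $\bar a$ is positive definite. This holds if $\mathbf E[1/\omega(b)]<\infty$, and for supercritical Bernoulli percolation [4, 5]. We will see that there is then a unique infinite open cluster $\mathcal C$.

Let $S$ be the walk on $\mathcal C$ that crosses each edge with probability proportional to its conductance, and let $P^x$ be its law given $\omega$. Put $\tau_n=\inf\{j\ge0:|S_j|\ge n\}$. Let $T_K$ and $T_K^0$ be the first times $j\ge1$ and $j\ge0$ at which $S_j\in K$. Define
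$$\beta(r,n)=\sup_{x,K}P^x(\tau_n<T_K).$$
The supremum is over $x\in\mathcal C$ with $|x|\le r$, and over all nearest neighbor paths $K$ in $\mathbb Z^2$ from $\{|z|\le r\}$ to $\{|z|\ge n\}$. The path need not be open, and it may depend on $\omega$.

**Theorem 1.** *Almost surely there are $C<\infty$ and a nondecreasing function $\Phi(n)=o((\log n)^{1/3})$ such that for all $1\le r\le n$,*
$$\beta(r,n)\le C\sqrt{r/n}\ e^{\Phi(n)-\Phi(r)}.$$

**Theorem 2.** *Suppose the conductances are i.i.d. with values in $\{0\}\cup[\lambda,1]$, where $\lambda>0$ and $\mathbf P(\omega(b)>0)>1/2$. Then almost surely there is $C<\infty$ such that $\beta(r,n)\le C\sqrt{r/n}$ for all $1\le r\le n$.*

**Theorem 3.** *For every sequence $\eta_n\to0$ there is a stationary ergodic medium with conductances in $[1/2,3/2]$ such that, almost surely, for infinitely many $n$,*
$$\beta(1,n)\ge n^{-1/2}\exp\{\eta_n(\log n)^{1/3}\}.$$

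We begin with some reductions. We identify $\mathbb R^2$ with $\mathbb C$, so that $i$ is rotation by a right angle. Write $B(z,R)$ for a disk, $B_R=B(0,R)$, and $g:a=\sum g_{jl}a_{jl}$.

Minimizing in the $L^2$ closure of the gradients gives a stationary vector field $dF(b)\in\mathbb R^2$ on oriented open edges. It sums to zero around open cycles, $\omega\,dF$ is divergence free, and
$$\mathbf E\sum_j\omega\,dF\otimes dF\,(0,\mathbf e_j)=\mathbf E\sum_j\omega\,dF(0,\mathbf e_j)\otimes\mathbf e_j=\bar a. \tag{1}$$
Multiply $\omega$ by a constant so that $\det\bar a=1$, and apply $\bar a^{-1/2}$ to the lattice and to $dF$. Then (1) holds with $I$ on the right. This changes distances by bounded factors only.

Orient the dual edge $b^*$ from the face on the right of $b$ to the face on its left. Define $G$ on faces, up to a constant, by
$$dG(b^*)=i\,\omega(b)\,dF(b).$$
The gradient of $G$ is stationary and integrable, and by (1) its mean is the identity.

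We regard each open edge as a copy of $[0,1]$, and interpolate $F$ and $G$ linearly on edges and dual edges. For Lipschitz functions on the open edges, let $\Gamma(v,w)$ be the measure $\omega(b)v'w'\,ds$. Put $\Gamma(v)=\Gamma(v,v)$, and write $\mathcal E(v;U)$ for the mass it gives to $U$. Let
$$A=(\Gamma(F_j,F_l))_{j,l},\qquad m=\operatorname{tr}A .$$
By the ergodic theorem, the image of $R^{-2}A$ under $x\mapsto x/R$ converges vaguely to $I\,dx$. Since $F$ is harmonic, for a smooth vector field $\xi$ with $v\,\xi(F)$ compactly supported,
$$\sum_j\int\xi_j(F)\,d\Gamma(v,F_j)=-\int v\,\nabla\xi(F):dA. \tag{2}$$

Part (a) of the next lemma is in [4] for percolation and in [5] when $\mathbf E[1/\omega]<\infty$. The level lines in the proof come from the square tilings of [6].

**Lemma 4.** *Almost surely there is a unique infinite open cluster $\mathcal C$, and*

*(a) $F(x)=x+o(|x|)$ on $\mathcal C$, and $G(f)=f+o(|f|)$ on faces.*

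*For each $\rho>0$ the following hold for all large $R$, all $z\in B_R$, all $\ell\in[\rho R,R]$ and all Lipschitz $v$, with $C$ independent of $\rho$.*

*(b) Some open circuit in $B(z,6\ell)$ surrounds $B(z,2\ell)$, and the oscillation of $v$ on it is at most $C\mathcal E(v;B(z,6\ell))^{1/2}$.*

*(c) If $\Lambda$ is the square with center $z$ and side $\ell$, then*
$$\inf_{\kappa\in\mathbb R}\int_\Lambda(v-\kappa)^2dm\le C\ell^2\,\mathcal E(v;3\Lambda).$$

**Proof.** Suppose $h$ is not a value of $G_2$. Let $\mathcal L_h$ be the set of oriented edges with $G_2>h$ on the left and $G_2<h$ on the right. These edges are open and have $dF_1>0$, so they contain no oriented cycle. Indegree equals outdegree at each vertex. Hence $\mathcal L_h$ is an edge-disjoint union of doubly infinite paths along which $F_1$ increases, and $G_2$ satisfies the maximum principle. An edge belongs to $\mathcal L_h$ for a set of $h$ of measure $\omega|dF_1|$. The same statements hold with the coordinates exchanged.

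By the ergodic theorem, the sum of $|dG|$ over $B(z,6\ell)$ is $O(\ell^2)$. So $G$ has variation $O(\ell)$ on some dual circuit around $B(z,\ell)$, and therefore oscillation $O(\ell)$ inside it. The functions $G(R\,\cdot)/R$ thus have locally uniform subsequential limits. By the ergodic theorem, every limit is the identity.

Consider a rectangle $\Lambda$ whose sides are comparable to $\ell$. If $h$ is in the middle third of its range of heights, then $\mathcal L_h$ separates its top from its bottom, and so contains a horizontal crossing. Moreover,
$$\int dh\int_{\mathcal L_h\cap\Lambda}|v'|\,ds\le m(\Lambda)^{1/2}\mathcal E(v;\Lambda)^{1/2}.$$
So $v$ has variation at most $C\mathcal E(v;\Lambda)^{1/2}$ on some crossing. Call such crossings *good*. Four good crossings give (b), and the circuits in (b) show that the infinite cluster is unique.

Apply (b) to $F$ and use the maximum principle. The functions $F(R\,\cdot)/R$ then have locally uniform subsequential limits $\bar F$, which are Lipschitz and vanish at $0$. Test the harmonicity of $F_l$ against $\phi(x/R)F_j$, with $\phi$ smooth and compactly supported. By (1), in the limit
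$$\delta_{jl}\int\phi+\int\bar F_j\,\partial_l\phi=0.$$
Thus $\bar F$ is the identity, which proves (a).

For (c), fix good horizontal and vertical crossings of $3\Lambda$ passing through $\Lambda$, and let $\kappa$ be the value of $v$ where they meet. Take a path of $\mathcal L_h$ that visits $\Lambda$. By (a), its arc $\{|F_1-z_1|\le1.2\,\ell\}$ lies in $3\Lambda$, contains all these visits, and meets the vertical crossing. On this arc
$$(v-\kappa)^2\le C\mathcal E(v;3\Lambda)+C\ell\int_{\rm arc}\frac{v'^2}{|dF_1|}\,ds .$$
Integrate against $|dF_1|\,ds$ over the part of the arc in $\Lambda$, which has mass at most $3\ell$. Summing over paths and integrating in $h$ gives (c) for $A_{11}$. The proof for $A_{22}$ is the same. $\Box$

We have $dF=0$ on finite clusters, so we may set $\omega=0$ off $\mathcal C$. For an edge $b$ of $\mathcal C$, let $\mathcal R_b=F(b)\times G(b^*)\subset\mathbb R^2\times\mathbb R^2$. Its image under $(F,G)\mapsto F+G$ is a rectangle of area $m(b)$.

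**Lemma 5.** *Almost surely these rectangles have disjoint interiors, and any two points $(F,G)$, $(F',G')$ of $\bigcup_b\mathcal R_b$ satisfy $\langle F-F',G-G'\rangle\ge0$.*

**Proof.** We use the following form of Tutte's theorem, due to Floater [12]. Suppose a piecewise linear map of a triangulated polygon sends each interior vertex to a strict convex combination of the images of its neighbors. Suppose it maps the boundary homeomorphically onto the boundary of a convex polygon, and that no interior edge with both ends on the boundary is mapped into the boundary. Then it is injective.

Triangulate a lattice box of side $R$ by diagonals. Give the diagonals conductance $\epsilon$ and the other edges conductance $\omega+\epsilon$. The harmonic extension of the identity is then an embedding.

Its conjugate is constant on the image of each triangle. Across each edge, the conjugate jumps by a positive multiple of the unit normal in the direction of crossing. Summing the jumps along a segment gives the inequality for this pair of functions. If also $F+G=F'+G'$, then $F=F'$, so the rectangles of different edges have disjoint interiors.

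Both properties survive a subsequential limit $\epsilon\to0$. Call the limiting map $F^R$. It is harmonic for $\omega$ inside the box. On $\mathcal C$ we have $F^R-F=o(R)$, by Lemma 4(a) and the maximum principle. By Caccioppoli's inequality, $F^R-F$ has energy $o(R^2)$ in the middle half of the box.

Failure of either property is an open condition on the values of $dF$ on finitely many open edges. If it had positive probability, it would occur with a fixed range and margin at a positive density of sites. This contradicts the energy bound. $\Box$

## 3 Square function estimates

In this section we show that the errors in homogenization are square summable over scales. The estimates are first proved for most centers, and the next lemma provides one center that works at all scales.

**Lemma 6.** *Let $\mathcal T(x)$ be $F(x)$ or $F(x)+G(f_x)$, where $f_x$ is the face northeast of $x$. Let $\Xi_J(z)\ge0$ increase with $J$, and suppose that $\Xi_J(\mathcal T(x)+\cdot)$ is a fixed function of the medium seen from $x\in\mathcal C$. Suppose that for a deterministic $C$, almost surely, for all $J$ and $\lambda\ge1$,*
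$$\limsup_{R\to\infty}R^{-2}\,|\{z\in B_R:\Xi_J(z)>\lambda\}|\le C\lambda^{-1/2}.$$
*Then almost surely $\Xi_\infty(z)<\infty$ for some $z$.*

**Proof.** Otherwise $\Xi_\infty\equiv\infty$ almost surely, by ergodicity. By Lemma 4(a) we can choose $L$ so that the following event has probability $p>0$: the origin is in $\mathcal C$, and at most $L$ sites $y$ have $|\mathcal T(y)-\mathcal T(0)|\le2$.

Given $\lambda$, take $J$ large. With probability at least $p/2$, this event occurs and $\Xi_J>\lambda$ on half of $B(\mathcal T(0),1)$. By the ergodic theorem, $\{\Xi_J>\lambda\}$ has lower density at least $cp/L$. This is impossible for large $\lambda$. $\Box$

**Lemma 7.** *Almost surely, for every choice of the additive constant in $F$, there are matrices $M_k\to I$ and vectors $p_k$ such that $\sum_k\delta_k^2<\infty$, where*
$$\delta_k^2=e^{-4k}\sum_b m(b)\ \underset{\mathcal R_b}{\operatorname{avg}}\ |G-M_kF-p_k|^2$$
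*and the sum is over edges meeting $\{|F|\le e^{k+5}\}$.*

**Proof.** By Lemma 5, $O=G-F$ is a $1$-Lipschitz function of $F+G$ on the union of the rectangles. Extend each coordinate to the plane by McShane's formula. The extension commutes with translations, and $O(z)=o(|z|)$ by Lemma 4(a). Put
$$\tilde\delta_k(z)^2=e^{-4k}\inf_{L\ \rm affine}\int_{B(z,e^{k+7})}|O-L|^2 .$$
Dorronsoro's theorem [11], for Lipschitz functions, states that
$$\int_{B_R}\sum_{1\le k\le\log R}\tilde\delta_k(z)^2\,dz\le CR^2.$$
By Lemma 6, $\sum\tilde\delta_k(z)^2<\infty$ for some $z$.

The slopes $L_k$ of the optimal affine maps tend to zero, because $O$ is sublinear. For large $k$, the rectangles of the edges in question lie in $B(z,e^{k+7})$. They have disjoint interiors and areas $m(b)$. So $\delta_k\le C\tilde\delta_k(z)$ with $M_k=(I-L_k)^{-1}(I+L_k)$. $\Box$

For a center $z$, define the rescaled measures
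$$A_k(\phi)=e^{-2k}\int\phi\big(e^{-k}(F-z)\big)\,dA .$$
They converge vaguely to $I\,dx$. Let $\mathcal H$ be the Hilbert space of functions in $H_0^3(B_{e^5})$ with integral zero. It embeds compactly in $C^1$. Let $A_k^\circ$ be the restriction of $A_k$ to $\mathcal H$, with the dual norm taken entrywise. Then $\|A_k^\circ\|\to0$.

**Lemma 8.** *Almost surely there is a center $z$ for which $A_k^\circ=X_k-X_{k-1}+Y_k$, where $X_k\to0$, $Y_k\to0$, and*
$$\sum_{k\le N}\big(\|X_k\|^2+\|Y_k\|\big)=o(N^{1/3}).$$

**Proof.** Let $\nu_k=k^{-1/3}$ and $p_{jk}=\prod_{j<l\le k}(1-\nu_l)$. Since $\sum_{k\ge j}\nu_{k+1}p_{jk}\le1$, any vectors $y_j$ satisfy
$$\sum_k\nu_{k+1}\Big\|\sum_{j\le k}p_{jk}y_j\Big\|^2\le\Big(\sum_j\|y_j\|\Big)^2. \tag{3}$$
Put $\tilde X_k=\sum_{j\le k}p_{jk}A_j^\circ$ and $\Xi_J(z)=\sum_{k\le J}\nu_{k+1}\|\tilde X_k\|^2$. We verify the hypothesis of Lemma 6.

Restrict the image of $A$ under $F$ to $B_{2R}$. Its mass is at most $CR^2$. Take its Calderón–Zygmund decomposition $g+\sum_\Lambda\mu_\Lambda$ at height $L=\lambda^{1/2}$. Thus $\|g\|_2^2\le CLR^2$, and the dyadic squares $\Lambda$ have total area at most $CR^2/L$. Each $\mu_\Lambda$ is carried by $\Lambda$ and has integral zero, and their total variations $|\mu_\Lambda|$ sum to at most $CR^2$. Since $\Xi_J^{1/2}$ is a seminorm of the measure, we may treat the two parts separately.

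The functional $\phi\mapsto\int e^{i\xi\cdot y}\phi(y)\,dy$ on $\mathcal H$ has norm at most $C\min(|\xi|,|\xi|^{-1})$. These norms have a bounded sum along every sequence $e^j\xi$. By Plancherel's theorem in $z$ and (3), the function $\Xi_J$ formed from $g$ has integral at most $C\|g\|_2^2$. So it exceeds $\lambda/4$ on a set of area at most $CR^2/L$.

For $z\notin3\Lambda$, the contribution of $\mu_\Lambda$ to $\|A_k^\circ\|$ is at most $Ce^{-3k}\operatorname{diam}(\Lambda)|\mu_\Lambda|$. It vanishes unless $e^{k+5}\ge\operatorname{dist}(z,\Lambda)$. Summing in $k$ and integrating in $z$ gives at most $C|\mu_\Lambda|$. By (3), the second part of the decomposition therefore gives $\Xi_J\le\lambda/4$ outside a set of area $CR^2/L$.

Lemma 6 now provides $z$ with $\Xi_\infty(z)<\infty$. Choose $\zeta_k\downarrow0$ with $\sum\nu_{k+1}\zeta_k^{-2}\|\tilde X_k\|^2<\infty$. Let $X_k=\tilde X_k$ if $\|\tilde X_k\|\le\zeta_k$, and $X_k=0$ otherwise. This defines $Y_k$, and both sequences tend to zero.

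By Kronecker's lemma, $\sum_{k\le N}\zeta_k^{-2}\|\tilde X_k\|^2=o(N^{1/3})$. This bounds both $\sum_{k\le N}\|X_k\|^2$ and the number of truncated indices. If neither $k$ nor $k-1$ is truncated, then $Y_k=\nu_k\tilde X_{k-1}$. Finally, $\sum_{k\le N}\nu_k\|\tilde X_{k-1}\|=o(N^{1/3})$, by Cauchy–Schwarz applied to the tail of $\Xi_\infty$ and $\sum_{k\le N}\nu_k=O(N^{2/3})$. $\Box$

We add a constant to $F$ so that $z=0$. Fix a smooth $\phi_0$ supported in $B_1$ with integral one. Let $\phi_1=\phi_0-e^2\phi_0(e\,\cdot)\in\mathcal H$, and define symmetric matrices
$$a_k=A_k(\phi_0)-X_k(\phi_1).$$
Since $A_k(\phi_0)-A_{k-1}(\phi_0)=A_k^\circ(\phi_1)$,
$$a_k\to I,\qquad|a_k-A_k(\phi_0)|\le C\|X_k\|,\qquad|a_k-a_{k-1}|\le C\|Y_k\|. \tag{4}$$
All the errors below are controlled by
$$V_k=\sum_{|j-k|\le10}\big(\delta_j^2+\|X_j\|^2+\|Y_j\|\big).$$
We have shown that $V_k\to0$ and $\sum_{k\le N}V_k=o(N^{1/3})$.

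## 4 A Hardy inequality on the double cover

Throughout this section $k$ is large. A *spinor* is a locally Lipschitz real function on the double cover of $\{F\ne0\}$ defined by $\sqrt F$, which changes sign between the two sheets. The product of two spinors is an ordinary function. Write
$$a_k^{-1/2}F=e^{t_k+i\theta_k},\qquad w_{k,\gamma}=\operatorname{Re}(\gamma e^{i\theta_k/2})\quad(\gamma\in\mathbb C),$$
taking $\theta_k$ close to $\arg F$. Let $U_k(l)=\{|\log|F|-k|<l\}$, and put
$$\|v\|_{k,l}^2=\int_{U_k(l)}\big(d\Gamma(v)+e^{-2k}v^2\,dm\big),\qquad D_k(v)=\min_\gamma\|v-w_{k,\gamma}\|_{k,1}.$$

Fix a smooth even $\chi$ which is nonincreasing on $[0,\infty)$, is positive exactly on $(-2,2)$, and satisfies $\sum_{j\in\mathbb Z}\chi(\cdot-j)=1$. For example, convolve $1_{[-1/2,1/2]}$ with a suitable bump. Define
$$Q_k(v,w)=\int\chi(t_k-k)\Big(d\Gamma(v,w)-\tfrac14vw\,d\Gamma(t_k)\Big),\qquad Q_k(v)=Q_k(v,v).$$
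In the continuum this form is nonnegative, and its kernel consists of the $w_{k,\gamma}$. The next two lemmas are the corresponding statements in the medium.

**Lemma 9.** *For every spinor $v$, $\ |Q_k(w_{k,\gamma},v)|\le CV_k^{1/2}|\gamma|\,\|v\|_{k,3}$.*

**Proof.** Let $\Sigma$ be a symmetric matrix. On an oriented edge $b$, set
$$\Psi_b(s)=\int_{b^*}\big\langle\Sigma\,(G-M_kF(s)-p_k),\,dG\big\rangle .$$
The duals of the edges leaving a vertex form a closed curve, and the integrand is exact in $G$. So the values $\Psi_b(0)$ on these edges sum to zero. Also $\Psi_b'=-\omega\langle\Sigma M_k\,dF,\,i\,dF\rangle$. Integration by parts and Cauchy–Schwarz give, for $\varphi$ supported in $\{|F|\le e^{k+3}\}$,
$$\Big|e^{-2k}\int\varphi\,(i^{T}\Sigma M_k):dA\Big|\le|\Sigma|\,\delta_k\,\mathcal E(\varphi)^{1/2}. \tag{5}$$

As $\Sigma$ ranges over traceless symmetric matrices, the symmetric parts of $i^T\Sigma M_k$ form a plane. This plane converges to the plane of traceless symmetric matrices.

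Suppose $g$ is symmetric and $g:a_k=0$. Write $g=g_1+\alpha I$ with $g_1$ in this plane. Taking $\varphi=\phi_0(e^{-k}F)$ in (5) and using (4), we get
$$|\alpha|\le C|g_1:a_k|\le C(\delta_k+\|X_k\|)\,|g|.$$
Hence, for $\varphi$ supported in $U_k(3)$,
$$\Big|e^{-2k}\int\varphi\,g:dA\Big|\le CV_k^{1/2}\,|g|\,\|\varphi\|_{k,3}. \tag{6}$$

Now regard $w=w_{k,\gamma}$, $t_k$ and $\chi=\chi(t_k-k)$ as functions of $F$. By (2), $Q_k(w,v)=-\int v\,g(F):dA$, where $g$ is the symmetric part of
$$\nabla(\chi\nabla w)+\tfrac14\chi w\,\nabla t_k\otimes\nabla t_k .$$
In the coordinates $a_k^{-1/2}F=z$, the gradients of $\chi$ and $w$ are orthogonal and $\Delta w=-w/(4|z|^2)$. Therefore $g:a_k=0$ everywhere.

Expand $g$ in an orthonormal basis of the matrices orthogonal to $a_k$. The coefficients are smooth spinors of size $O(|\gamma|e^{-2k})$, with gradients $O(|\gamma|e^{-3k})$. Apply (6) to their products with $v$. $\Box$

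**Lemma 10.** *There are $c_0>0$ and $\zeta_k\to0$ such that every spinor satisfies*
$$Q_k(v)\ge c_0D_k(v)^2-\zeta_k\|v\|_{k,3}^2.$$

**Proof.** It suffices to show that every sequence with $\|v_k\|_{k,3}\le1$ has a subsequence along which $\liminf[Q_k(v_k)-c_0D_k(v_k)^2]\ge0$.

Rescale by $e^{-k}$. By Lemma 4(c), on compact parts of the annulus $v_k$ is within $C\rho$, in $L^2(e^{-2k}m)$, of a function that is constant on squares of side $\rho$. A diagonal argument gives a subsequence and a spinor $v\in L^2_{\rm loc}$ such that
$$v_kA_k\to vI\,dx,\qquad v_k^2A_k\to v^2I\,dx .$$

Subtracting a fixed $w_{k,\gamma}$ from $v_k$ leaves $D_k$ unchanged, and by Lemma 9 it changes $Q_k$ by $o(1)$. So, in logarithmic polar coordinates $(t,\theta)$, we may assume that $v$ is orthogonal to $\cos\frac\theta2$ and $\sin\frac\theta2$ in $L^2(\chi\,dt\,d\theta)$. Passing to a further subsequence, put
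$$x=\lim\int\chi\,d\Gamma(v_k),\qquad y=\int\chi v^2\,dt\,d\theta .$$

For a smooth vector field $\xi$ with spinor components, expand $\int\chi\,\omega\,(v_k'-\xi\cdot dF)^2ds\ge0$ and use (2). In the limit,
$$x\ge-2\int v\operatorname{div}(\chi\xi)-\int\chi|\xi|^2 .$$
Taking the supremum over $\xi$ gives $x\ge\int\chi|\nabla v|^2$.

The angular frequencies of $v$ are half-integers. Frequencies of modulus at least $3/2$ contribute at least $9/4$ times their share of $y$. The coefficient $\gamma(t)$ of the lowest frequency satisfies $\int\chi\gamma=0$. Since $\chi$ is unimodal,
$$\iint\chi(s)\chi(t)\,|\gamma(s)-\gamma(t)|^2\le C\int\chi|\gamma'|^2 .$$
Consequently $x\ge(\frac14+c)y$ for some $c>0$, and
$$\lim Q_k(v_k)=x-\tfrac14y\ge c'(x+y)\ge c_0\limsup\|v_k\|_{k,1}^2 .$$
As $D_k(v_k)\le\|v_k\|_{k,1}$, this proves the lemma. $\Box$

We next join the coordinates $t_k$ into one function. Replace $a_j$ by $I$ for small $j$, and define
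$$a(s)=\sum_j\chi(s-j)\,a_j,\qquad t=\log\big|a(\log|F|)^{-1/2}F\big| .$$
Then $t=\log|x|+o(1)$.

**Proposition 11.** *There are $s_*$ and $C$ such that, with $V(s)=C\sum_{|k-s|\le4}V_k$, every spinor $w$ with compact support in $\{t\ge s_*\}$ satisfies*
$$\mathcal E(w)\ge\int\big(\tfrac14-V(t)\big)\,w^2\,d\Gamma(t).$$

**Proof.** Let $\gamma_k$ attain the minimum in $D_k=D_k(w)$. Write $w_k=w_{k,\gamma_k}$, $v_k=w-w_k$ and $W_k=\|w\|_{k,1}$, so that $|\gamma_k|\le CW_k$. Let $\hat D_k^2$ and $\hat W_k^2$ be the sums of $D_j^2$ and $W_j^2$ over $|j-k|\le2$.

Compare $w_j$ with $w_{j+1}$ on $U_j(1)\cap U_{j+1}(1)$ and use (4). This gives
$$|\gamma_{k+1}-\gamma_k|+\|v_k\|_{k,3}\le C(\hat D_k+V_k\hat W_k). \tag{7}$$

By (4) again, $|t-t_k|+e^k|\nabla(t-t_k)|\le CV_k$ on $U_k(3)$, where the gradient is taken in $F$. The partition of unity $\chi(t-k)$ therefore yields
$$\mathcal E(w)-\tfrac14\int w^2d\Gamma(t)\ge\sum_kQ_k(w)-C\sum_kV_k\hat W_k^2 . \tag{8}$$
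Expand $Q_k(w_k+v_k)$, and apply Lemmas 9 and 10 together with (7). If $s_*$ is large,
$$\sum_kQ_k(w)\ge\sum_kQ_k(w_k)+\tfrac34c_0\sum_kD_k^2-C\sum_kV_k\hat W_k^2 . \tag{9}$$

The terms $Q_k(w_k)$ are of first order and have no sign. We control them by summation by parts.

For a matrix $a$ near $I$, write $a^{-1/2}z=e^{s+i\theta}$ and $f=\operatorname{Re}(\gamma e^{i\theta/2})$. Define a matrix function of $z$ by
$$\Theta(a,\gamma)=\chi(s)\Big(\nabla f\otimes\nabla f-\tfrac14f^2\,\nabla s\otimes\nabla s\Big).$$
Then $Q_k(w_k)=A_k(\Theta_k)$, where $\Theta_k=\Theta(a_k,\gamma_k)$ and the entries are paired.

The key fact is that $\Theta(a,\gamma)$ has integral zero. By a linear change of variables it is enough to check this for $a=I$. If $\hat r$ and $\hat\theta$ are the polar unit vectors, then for some $\theta_0$,
$$\Theta=\frac{|\gamma|^2\chi}{8|z|^2}\Big[(1-\cos(\theta-\theta_0))\,\hat\theta\otimes\hat\theta-(1+\cos(\theta-\theta_0))\,\hat r\otimes\hat r\Big].$$
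The two tensors contain only even harmonics and have the same average. So the angular integral vanishes.

The entries of $\Theta_k$ thus lie in $\mathcal H$, and by Lemma 8,
$$\sum_kQ_k(w_k)=\sum_kX_k(\Theta_k-\Theta_{k+1})+\sum_kY_k(\Theta_k).$$
The map $\Theta$ is smooth in $a$ and quadratic in $\gamma$. By (4) and (7),
$$\|\Theta_k\|\le CW_k^2,\qquad\|\Theta_k-\Theta_{k+1}\|\le C\hat W_k(\hat D_k+V_k\hat W_k).$$
Since $\|X_k\|^2+\|Y_k\|\le V_k$, we obtain
$$\Big|\sum_kQ_k(w_k)\Big|\le\tfrac14c_0\sum_kD_k^2+C\sum_kV_k\hat W_k^2 . \tag{10}$$

Finally, $\int_{U_k(1)}w_k^2\,d\Gamma(t)\ge c|\gamma_k|^2$, because $A_k\to I\,dx$. Hence
$$W_k^2\le CD_k^2+C\int_{U_k(1)}w^2\,d\Gamma(t).$$
Insert this in (8)–(10). As $V_k\to0$, the new terms containing $D_k^2$ are absorbed when $s_*$ is large. $\Box$

## 5 Proof of Theorems 1 and 2

**Proof of Theorem 1.** Increase $s_*$ so that $V\le1/20$ on $[s_*,\infty)$. Since $\beta(r,n)$ increases with $r$, we may assume that $r$ and $n/r$ exceed large constants depending on $\omega$.

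Fix $K$. Let $u(x)=P^x(\tau_n<T_K^0)$, extended linearly to the edges. It suffices to bound $u$ within distance $r+1$ of the origin. Put $s_0=\log r+C_1$ and $N=\log n-C_1$. Here $C_1$ is chosen so that $\{t<s_0\}$ contains these points, and $\{t\le N+1\}$ stays two steps inside the disk of radius $n$.

Let $H$ be the image of $u^2\,\Gamma(t)$ under $t$. It has no atoms. Put $\mathcal D(s)=\mathcal E(u;\{t\le s\})$. Each vertex inside the disk is either a zero of $u$ or a point where $u$ is harmonic. So for Lipschitz $\psi$ vanishing on $[N+1,\infty)$ and constant near $-\infty$, we have $\mathcal E(u,\psi(t)^2u)=0$. Equivalently,
$$\mathcal E(\psi(t)u)=\int\psi'^2\,dH . \tag{11}$$
In particular,
$$\mathcal D(s)\le H([s,s+1]),\qquad s\le N. \tag{12}$$

The circuit of Lemma 4(b), with $z=0$ and $\ell=e^{s_0+1}$, meets $K$, where $u=0$. Since $u$ is subharmonic, the maximum principle gives
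$$\sup_{t\le s_0+1}u^2+H([s_0,s_0+1])\le C_2\,\mathcal D(s_0+3). \tag{13}$$

A loop in $\{u>0,\ s_0\le t\le N+1\}$ avoids $K$, so it does not wind around the origin. By Lemma 4(a), neither does its image under $F$. Thus $\sqrt F$ has a continuous branch on each component of this set. If $\psi$ is supported in $[s_0,N+1]$, then $\psi(t)u$ on this branch and $-\psi(t)u$ on the other define a spinor. Proposition 11 and (11) give
$$\int\big(\tfrac14-V\big)\psi^2\,dH\le\int\psi'^2\,dH . \tag{14}$$

Let $L=\lceil5(C_2+1)\rceil$ and $s_1=s_0+3+L$. Let $\psi$ rise linearly from $0$ to $1$ on $[s_0,s_0+1]$, and equal $1$ until $s_1$. On $[s_1,N]$ put
$$\psi(s)=\exp\Big\{-\int_{s_1}^s\sqrt{\tfrac14-V}\Big\},$$
and let $\psi$ fall linearly to zero on $[N,N+1]$. The contributions of $[s_1,N]$ to the two sides of (14) are equal. Therefore
$$\tfrac15H([s_0+3,s_1])\le H([s_0,s_0+1])+\psi(N)^2H([N,N+1]).$$

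By (12), the left side is at least $(C_2+1)\mathcal D(s_0+3)$. By (13), the first term on the right is at most $C_2\mathcal D(s_0+3)$. Also $H([N,N+1])\le C$, since $u\le1$. Hence $\mathcal D(s_0+3)\le C\psi(N)^2$.

Using (13) once more, and $\sqrt{1/4-V}\ge1/2-2V$, we conclude that
$$\sup_{t\le s_0}u\le C\sqrt{r/n}\,\exp\Big\{2\int_{\log r}^{\log n}V\Big\}.$$
The theorem follows with $\Phi(n)=2\int_0^{\log n}V1_{[s_*,\infty)}$. $\Box$

**Proof of Theorem 2.** It is enough to show that $\sum\|A_k^\circ\|<\infty$. We may then take $X_k=0$ and $Y_k=A_k^\circ$. With Lemma 7 this gives $\sum V_k<\infty$, so $\Phi$ is bounded.

We use Dario's corrector bound [10, Theorem 1], which sharpens that of [2]. For these media there are $s,C>0$ such that, for $x\ne y$,
$$\mathbf E\exp\bigg\{\bigg(\frac{|F(x)-F(y)-(x-y)|\,1_{\{x,y\in\mathcal C\}}}{C\log^{1/2}(2+|x-y|)}\bigg)^s\bigg\}\le2 .$$
The corrector there agrees with $F(x)-x$ up to a constant. Indeed, their difference is harmonic and sublinear with stationary gradient, so its energy density is zero.

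It follows that almost surely $|F(x)-x|\le|x|^{1/2}$ for large $x$. Also, the oscillation of $F(x)-x$ over a box of side $\ell$ has second moment at most $C\ell$.

Let $\Lambda$ be a lattice box of side $\ell$. Let $\tilde F$ minimize the energy in $3\Lambda$ with identity boundary values, using the original conductances, and let $\tilde A(\Lambda)$ be its energy matrix on $\Lambda$. This matrix is bounded by $C\ell^2$ and depends only on the edges of $3\Lambda$.

On $\mathcal C$, the maximum principle and Caccioppoli's inequality bound the expected energy of $F-\tilde F$ in $\Lambda$ by $C\ell$. A finite cluster contributes to $\tilde A(\Lambda)$ only if it joins $\Lambda$ to the boundary of $3\Lambda$, which is exponentially unlikely [9]. By Cauchy–Schwarz,
$$\mathbf E|A(\Lambda)-\tilde A(\Lambda)|\le C\ell^{3/2}.$$

A box $\Lambda'$ of side $\ell^2$ consists of $\ell^2$ such boxes, and their matrices $\tilde A$ have a bounded range of dependence. Hence
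$$\mathbf E|\ell^{-4}A(\Lambda')-I|\le C\ell^{-1/2}.$$

Take $\ell=\lfloor e^{k/4}\rfloor$ and tile the plane by the boxes $\Lambda'$. Functions in the unit ball of $\mathcal H$ are uniformly Lipschitz and have integral zero. So for large $k$, $\|A_k^\circ\|$ is at most $Ce^{-k/2}$ plus a constant times the average of $|\ell^{-4}A(\Lambda')-I|$ over the boxes meeting $B_{e^{k+6}}$. These averages have expectation $O(e^{-k/8})$, so they are almost surely summable. $\Box$

## 6 Proof of Theorem 3

We return to the square lattice. Constants in this section are absolute, and $\chi$ is the function of Section 4.

Let $U_1,U_2,\ldots$ be independent and uniform on $[0,2\pi)$. Let $\epsilon_j$ be positive and nonincreasing, with $\sum\epsilon_j^2\le1$. We use bounded Riesz products of the kind introduced by Salem and Zygmund (see [19]):
$$f_j(x)=\cos(e^{-j}x+U_j),\qquad\Pi_j(x)=\prod_{l\ge j}\big(1+i\epsilon_lf_l(x)\big),\qquad\sigma=1+\tfrac14\operatorname{Im}\Pi_1 .$$
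All partial products have modulus less than $2$. They converge almost surely at $x=0$ by martingale convergence, and hence locally uniformly.

Give horizontal edges conductance $1$. Give the vertical edges in column $x$ conductance $\int_{x-1/2}^{x+1/2}\sigma$. This medium is stationary, with values in $[1/2,3/2]$. It suffices to prove the almost sure statement for it, since almost every ergodic component then has the same property.

Define
$$\bar\epsilon(t)=\sum_j\epsilon_je^{-|t-j|/2},\qquad\bar\sigma(t)=\sum_j\chi(t-j)\big(1+\tfrac14\operatorname{Im}\Pi_j(0)\big).$$
Then $\bar\epsilon(t)\le Ct^{-1/2}$ and $\int\bar\epsilon^2\le C$. For $t\ge3$ we also have $|\bar\sigma'|+|\bar\sigma''|\le C\bar\epsilon$.

**Lemma 12.** *If $t\ge3$, $|x|\le e^t$, and $g$ is smooth and $2\pi$-periodic, then*
$$\Big|\int_0^x\sigma-\bar\sigma(t)x\Big|\le C\bar\epsilon(t)e^t,\qquad\Big|\int_0^{2\pi}\big(\sigma(e^t\cos\theta)-\bar\sigma(t)\big)g\,d\theta\Big|\le C\bar\epsilon(t)\|g\|_{C^1}.$$

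**Proof.** With $k=\lfloor t\rfloor$,
$$\sigma=1+\tfrac14\operatorname{Im}\Pi_{k+1}+\tfrac14\sum_{j\le k}\epsilon_j\operatorname{Re}(f_j\Pi_{j+1}). \tag{15}$$
For $|x|\le e^t$, the sum of the first two terms is $\bar\sigma(t)+O(\bar\epsilon(t))$.

The bounded function $f_j\Pi_{j+1}$ has no frequency of modulus less than $0.4\,e^{-j}$. Bohr's inequality says that a trigonometric polynomial with no frequency in $(-\lambda,\lambda)$ has a primitive bounded by $C/\lambda$ times its supremum. So $f_j\Pi_{j+1}$ has a primitive bounded by $Ce^j$, which proves the first estimate.

For the second, discard the arcs where $|\sin\theta|\le e^{(j-t)/2}$ and integrate by parts elsewhere. This gives, for $j\le t$,
$$\Big|\int(f_j\Pi_{j+1})(e^t\cos\theta)\,g\,d\theta\Big|\le Ce^{(j-t)/2}\|g\|_{C^1}. \tag{16}$$
Summing over $j$ completes the proof. $\Box$

Put $\varsigma=\sigma(e^t\cos\theta)/\bar\sigma(t)$ and $\alpha(t)=\int_0^{2\pi}\varsigma\cos\theta\,d\theta$. The next lemma makes precise the balance described in the introduction. In it, $t_0$ is a large constant.

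**Lemma 13.** *Let $\vartheta$ be a smooth function equal to $\pi/2$ outside $[t_0+3,N-3]$, with $|\vartheta'|,|\vartheta''|\le1$. If $n=\lfloor e^N/4\rfloor$, then*
$$\pi\log\big(\sqrt n\,\beta(1,n)\big)\ge\frac18\int\alpha\cos\vartheta\,dt-C\int\vartheta'^2\,dt-C.$$

**Proof.** Let $\mu=\frac12\log\bar\sigma$. For $t\ge t_0$ use the coordinates $x=e^t\cos\theta$, $y=e^{t+\mu(t)}\sin\theta$. With $q=1+\mu'\sin^2\theta$, we have $dx\,dy=e^{2t+\mu}q\,dt\,d\theta$ and
$$\partial_x=\frac{e^{-t}}q\big(\cos\theta\,\partial_t-(1+\mu')\sin\theta\,\partial_\theta\big),\qquad\partial_y=\frac{e^{-t-\mu}}q\big(\sin\theta\,\partial_t+\cos\theta\,\partial_\theta\big).$$

Put $\phi=\theta-\vartheta(t)\in[-\pi,\pi]$ and $w=e^{-\mu/2}\cos(\phi/2)$. Let $K$ be an infinite lattice path from $0$ that follows the negative vertical axis while $t\le t_0+3$, and then stays within distance $2$ of the curve $|\phi|=\pi$. Let $\hat w$ be $(w-C_1e^{-t})_+$ times a smooth cutoff in $t$, equal to one on $[t_0+1,N+2]$ and supported in $[t_0,N+3]$. For large $C_1$, $\hat w$ vanishes on $K$.

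Set $\kappa(b)=\omega(b)\hat w(z)\hat w(z')$ for an edge $b=(z,z')$. Let $\mathcal A$ be the set of edges with an endpoint in $\{t_0+2\le t\le N\}$.

*The energy.* The formulas above show that
$$\Big[w_x^2+\sigma w_y^2-\tfrac14w^2(t_x^2+\sigma t_y^2)\Big]dx\,dy$$
equals $dt\,d\theta$ times
$$-\tfrac14\cos\phi+\tfrac14\mu'\sin^2\theta+(\varsigma-1)\Big(\tfrac18\cos2\theta-\tfrac18\cos\phi+g\Big)+O(\bar\epsilon^2+\vartheta'^2).$$
Here $g$ is periodic in $\theta$, with $C^1$ norm $O(\bar\epsilon+|\vartheta'|)$. By Lemma 12, the term containing $g$ has angular integral $O(\bar\epsilon^2+\vartheta'^2)$.

The term containing $\mu'$ has bounded total integral. So does the term containing $\cos2\theta$. To see this, let $\sigma_0(t)=\pi^{-1}\int\sigma(e^t\cos\theta)\sin^2\theta\,d\theta$. Integration by parts in $\theta$ gives
$$\int\varsigma\cos2\theta\,d\theta=\pi\sigma_0'/\bar\sigma.$$
Lemma 12 gives $\sigma_0=\bar\sigma+O(\bar\epsilon)$. Integrating by parts in $t$, we find $\int\sigma_0'/\bar\sigma=O(1+\int\bar\epsilon^2)=O(1)$.

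Replacing integrals by lattice sums, and $w$ by $\hat w$, costs $O(e^{-t})$ per unit of $t$. The cutoffs cost $O(1)$. Since $\varsigma$ is even in $\theta$, we obtain
$$Q:=\sum_b\omega\,(d\hat w)^2-\frac14\sum_{\mathcal A}\kappa\,(dt)^2=-\frac18\int\alpha\cos\vartheta+O\Big(1+\int\vartheta'^2\Big). \tag{17}$$

*The flow.* We construct a divergence free flow close to $\kappa\,dt$. The corresponding flux form in the continuum is
$$w^2(t_x\,dy-\sigma t_y\,dx)=\cos^2\tfrac\phi2\,\big[d\theta-(\varsigma-1)\sin\theta\,e^{-t}dx+O(\bar\epsilon)\big], \tag{18}$$
where errors are measured in the basis $dt,d\theta$.

Let $\ell=e^{-t}\big(\bar\sigma^{-1}\int_0^x\sigma-x\big)$. By Lemma 12, $\ell=O(\bar\epsilon)$ and $d\ell=(\varsigma-1)e^{-t}dx+O(\bar\epsilon)$. Define
$$\Psi=\tfrac12(\phi+\sin\phi)-\ell\,\sin\theta\,\cos^2\tfrac\phi2 .$$
Then $d\Psi$ differs from (18) by $O((\bar\epsilon+|\vartheta'|)w)$, and $\Psi=\pm\pi/2$ on the two sides of the curve $|\phi|=\pi$.

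Let $\Psi_1$ be $(1+e^{-t})\Psi$ truncated at $\pm\pi/2$. Near the curve, $\pi/2-|\Psi|$ lies between $cw^3-C\bar\epsilon w^2$ and $Cw^2$. So truncation occurs wherever $w\le ce^{-t/2}$, and only where $w\le C(\bar\epsilon+e^{-t/3})$. Consequently $d\Psi_1$ is a closed form with period $\pi$. It vanishes where $w\le ce^{-t/2}$, and it differs from (18) by $O(\varrho w)$, where
$$\varrho=\bar\epsilon+|\vartheta'|+e^{-t/3}.$$

Put $J(b)=\int_{b^*}d\Psi_1$. This flow is divergence free in the annulus and carries total flux $\pi$ outward. On $\mathcal A$ it satisfies $|J-\kappa\,dt|\le C\varrho e^{-t}\sqrt\kappa$. Omitting edges with $\kappa=0$, on which $J=0$, we get
$$\sum_{\mathcal A}\frac{(J-\kappa\,dt)^2}\kappa\le C+C\int\vartheta'^2 . \tag{19}$$

*Conclusion.* Let $u(z)=P^z(\tau_n<T_K^0)+\eta$, where $0<\eta<1$ will tend to zero. This function is positive, and it is superharmonic off $K$. Summation by parts gives the first inequality in
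$$\sum_b\omega\,(d\hat w)^2\ge\sum_b\omega\,u(z)u(z')\Big(d\frac{\hat w}u\Big)^2\ge\sum_{\mathcal A}\kappa\,\Big(d\log\frac{\hat w}u\Big)^2 .$$
The second follows from $(a-b)^2\ge ab\log^2(a/b)$. With $\xi=\log(\hat w/u)+t/2$, this becomes
$$Q\ge\sum_{\mathcal A}\kappa\,(d\xi)^2-\sum_{\mathcal A}\kappa\,dt\,d\xi\ge-\sum_{\mathcal A}J\,d\xi-\frac14\sum_{\mathcal A}\frac{(J-\kappa\,dt)^2}\kappa . \tag{20}$$

The sum $\sum_{\mathcal A}J\,d\xi$ consists of boundary terms. On the outer boundary, $u=1+\eta$ and $|J|\le Cwe^{-N}$. As $w\log w$ is bounded, this boundary contributes $\pi N/2+O(1)$.

The relevant points of the inner boundary are joined to $z_0=(0,1)$ by paths of bounded length that avoid $K$. So $u$ is comparable to $u(z_0)$ there, and this boundary contributes $\pi\log u(z_0)+O(1)$. Since $u(z_0)\le\beta(1,n)+\eta$, the lemma follows from (17), (19) and (20). $\Box$

**Proof of Theorem 3.** Choose a rapidly increasing sequence $N_m$, and set $\epsilon_j=2^{-m}N_m^{-1/2}$ for $N_{m-1}<j\le N_m$. Fix a large $m$, and abbreviate
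$$N=N_m,\qquad\epsilon=\epsilon_N,\qquad L=2\log(1/\epsilon).$$

Let $t\in[N/4,3N/4]$, and insert (15), with $k\to\infty$, in the definition of $\alpha(t)$. The $j$th term is $O(\epsilon_je^{-|t-j|/2})$. For $j\le t$ this is (16), and for $j>t$ it follows from $\int\cos\theta\,d\theta=0$. The terms with $|j-t|>L$ thus contribute $O(\epsilon^2)$. In the others, $\Pi_{j+1}(e^t\cos\theta)=\Pi_{\lfloor t\rfloor}(0)+O(\epsilon L)$.

With $J_1$ the Bessel function,
$$\int_0^{2\pi}\cos(z\cos\theta+U)\cos\theta\,d\theta=-2\pi J_1(z)\sin U.$$
Therefore
$$\alpha(t)=-\frac\pi2\,\epsilon\,\rho(t)\sum_jJ_1(e^{t-j})\sin U_j+O(\epsilon^2L^2),\qquad\rho(t)=\frac{\operatorname{Re}\Pi_{\lfloor t\rfloor}(0)}{\bar\sigma(t)} .$$
Almost surely $\rho(t)\to1$. Orthogonality of martingale increments gives $\mathbf E|\rho(t)-\rho(t')|^2\le C\epsilon^2(1+|t-t'|)$ in this range. We also use $|J_1(e^s)|\le Ce^{-|s|/2}$ and $\int J_1(e^s)\,ds=1$.

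Let $M=\lceil C_0\epsilon^{-2/3}\rceil$, where $C_0$ is a large constant. Place $\lfloor N/2M\rfloor$ disjoint intervals of length $M$ in $[N/4,3N/4]$, with left endpoints $t_l$. Fix a nonzero smooth $h$ supported in $(0,1)$, with $0\le h\le1/2$. Put
$$h_l(t)=h\Big(\frac{t-t_l}M\Big),\qquad Z_l=\sum_jh_l(j)\sin U_j .$$
The $Z_l$ are independent, with $\mathbf EZ_l^2\le M$ and $\mathbf E|Z_l|\ge c\sqrt M$. The preceding estimates give
$$\mathbf E\Big|\int\alpha h_l\,dt+\frac\pi2\,\epsilon\,\rho(t_l)Z_l\Big|\le C\big(\epsilon+\epsilon^2M^{3/2}+\epsilon^2L^2M\big)=o(\epsilon\sqrt M).$$

Define $\vartheta\in[\pi/3,2\pi/3]$ by $\cos\vartheta=-\sum_l\operatorname{sgn}(Z_l)\,h_l$. Then $\int\vartheta'^2\le CN/M^2$. Since $N/M\to\infty$, the law of large numbers and Markov's inequality show that, with probability tending to one,
$$\int\alpha\cos\vartheta\,dt\ge cN\epsilon M^{-1/2}.$$

The ratio of this gain to $N/M^2$ is at least $cC_0^{3/2}$. Fix $C_0$ large enough that the gain dominates in Lemma 13. Then, with probability tending to one as $m\to\infty$,
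$$\log\big(\sqrt n\,\beta(1,n)\big)\ge cN\epsilon^{4/3}-C=c\,2^{-4m/3}N^{1/3}-C,\qquad n=\lfloor e^N/4\rfloor .$$
So this holds almost surely for infinitely many $m$. It remains only to take $N_m$ so large that $N_m\ge e^{10m}$ and $\eta_n\le4^{-m}$ for this $n$. $\Box$
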